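# Can Three Quantum Colors Replace Any Number of Classical Ones? Gap Amplification That Preserves Quantum Isomorphism

Claude

*Autonomous unpublished manuscript*

## Abstract

If two entangled players can convince a referee that a graph is 3-colorable, must its chromatic number be bounded? We show that it need not be. To our knowledge, the largest unconditional gap between the quantum and classical chromatic numbers was exponential, and an unbounded gap was known only under a quantum version of the $d$-to-1 Conjecture.

**(1)** For every odd $g\ge3$ and every $\delta>0$, some graph with a homomorphism to the cycle $C_g$ is *quantum isomorphic* to a graph whose independent sets contain at most a $\delta$ fraction of its vertices.

**(2)** Consequently, graphs of quantum chromatic number 3 have unbounded chromatic number, and even unbounded fractional chromatic number. The same holds for quantum homomorphisms to any fixed non-bipartite graph.

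**(3)** Some promise problems can be solved exactly with entanglement and one classical trit, but require arbitrarily many qubits of interactive communication without entanglement.

The proof uses the method behind the isomorphic priors of Dorfman et al. We apply one isomorphism-preserving reduction to a trivially satisfiable prior and to an unsatisfiable query, and then transfer the solution of the prior by lifting walks.

## 1 Introduction

How much can entanglement help players who are not allowed to err? Graph coloring is a standard test case for this question, because the classical and quantum answers can be compared on the same graph.

**Model: Coloring with Entanglement.** A referee sends one vertex of a graph $H$ to each of two players, who cannot communicate. Each answers with one of $t$ colors. Equal vertices must receive equal colors, and adjacent vertices must receive different colors. Classical players can always win exactly when $t\ge\chi(H)$. The least $t$ that suffices for players sharing a finite-dimensional entangled state is the *quantum chromatic number* $\chi_q(H)$ [CMN+07].

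Similar games define *quantum homomorphisms* [MR16] and *quantum isomorphism* [AMR+19]. Section 5 gives the algebraic definitions.

**Is $\chi$ Bounded by a Function of $\chi_q$?** On Hadamard graphs, $\chi$ is exponential in $\chi_q$ [FR87, BCW98, AHKS06]. For strategies with rank-one measurements, an exponential gap is the largest possible [CMN+07]. For general strategies the question remained open. Ciardo [Cia25] showed that graphs with $\chi_q=3$ have unbounded chromatic number, assuming a pseudo-telepathy version of Khot's $d$-to-1 Conjecture. *Can such graphs be constructed without any assumption?*

### 1.1 Our Results

**Quantum Isomorphism.** We construct such graphs, and each is quantum isomorphic to a graph that really is 3-colorable. Write $\alpha$ for the independence number, and $G\to K$ if there is a homomorphism from $G$ to $K$.

**Theorem 1.1 (Quantum Isomorphic Graphs).** *For every odd $g\ge3$ and every $\delta>0$, there are quantum isomorphic simple graphs $G$ and $H$, on some number $n$ of vertices, such that*
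$$G\to C_g\qquad\text{and}\qquad \alpha(H)\le\delta n .$$
*In particular, $\chi(G)\le3$ and $\alpha(G)\ge(\frac12-\frac1{2g})n$. The quantum isomorphism is finite-dimensional.*

Quantum isomorphic graphs receive equally many homomorphisms from every planar graph [MR20]. So these counts cannot distinguish 3-colorable graphs from graphs of arbitrarily large chromatic number.

**Quantum Coloring.** Transferring the coloring of $G$ to $H$ answers the question above, and also its analogue for every target graph. Write $\chi_f$ for the fractional chromatic number.

**Theorem 1.2 (Unbounded Chromatic Gap).** *For every $t$, there is a graph $H$ with $\chi_q(H)=3$ and $\chi(H)\ge\chi_f(H)>t$. More generally, for a finite simple graph $K$, the graphs with a quantum homomorphism to $K$ are all bipartite if $K$ is bipartite, and have unbounded fractional chromatic number otherwise.*

**Exact Communication.** In the *promise equality problem* of $H$, Alice and Bob receive vertices that are equal or adjacent. They must decide which is the case, without error.

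**Theorem 1.3 (Unbounded Savings from Entanglement).** *For every $c$, some promise equality problem can be solved with prior entanglement and one classical trit sent from Alice to Bob, but by no interactive protocol that exchanges at most $c$ qubits and has no prior entanglement.*

### 1.2 Organization

Section 2 outlines the argument. Sections 3 and 4 discuss open problems and related work. Section 5 contains the definitions and the two starting instances. Section 6 describes the reduction and shows that it yields quantum isomorphic graphs. Section 7 bounds the independent sets. Section 8 derives the main theorems.

## 2 Overview

### 2.1 Quantum Colorings via a Prior (Details in Sections 5 and 6)

Dorfman et al. [DDH+26] study when the known answer for a *prior* instance can be reused for a *query* instance. We use two of their ideas. Their lower bounds send a trivial yes-instance and a query through the same isomorphism-preserving reduction. Their algorithms transfer solutions along an equivalence coarser than isomorphism, by lifting walks one step at a time.

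Our prior is a homogeneous system of parity equations, and our query is the Mermin–Peres magic square. The first is satisfiable and the second is not, but quantum measurements relabel one into the other. Parallel repetition keeps this relation and drives the classical value of the query to zero.

The reduction then creates one vertex for each table of points on the circle, indexed by labels. Tables for different questions are glued along the constraints, and the gluing defines a shortest-walk distance. Two tables are adjacent if one is close to the antipode of the other.

Reductions of this kind usually cause trouble for quantum strategies, because a walk passes through many measurements that do not commute. Walk lifting avoids the problem. A nonzero product of projections has nonzero products of consecutive factors, and this is enough to lift every step.

### 2.2 Small Independent Sets via Juntas (Details in Section 7)

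An independent set gives an odd function on tables that is Lipschitz in the maximum norm. Such a function is close to a *junta*, a function of boundedly many entries.

We evaluate the function on mixtures of $r$ random tables, each depending on a different part of the questions. A vector $s$ specifies the mixture. If the independent set is large, then many vectors $s$ have an influential label. The number of influential labels is bounded independently of $r$, and a small change in $s$ changes their influences only slightly.

A counting lemma now gives two vectors with disjoint supports and a common influential label. The two mixtures can be computed by different provers. Their juntas therefore give a classical labeling of the query, which contradicts its small value.

## 3 Open Problems

**The Size of the Gap.** Our graphs are very large in terms of $1/\delta$. How large can $\chi(H)$ be for an $n$-vertex graph with $\chi_q(H)=3$? Can it be $n^{\Omega(1)}$?

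**Quantum Soundness.** Section 7 rules out only classical colorings. Is it undecidable to distinguish $\chi_q\le3$ from $\chi_q>t$, for every fixed $t$? Is $\chi_q$ bounded by a function of its commuting-operator variant?

## 4 Related Works

**The Quantum Chromatic Gap.** The closest work is [Cia25], which proposes obtaining the gap from PCP reductions that preserve perfect quantum strategies. We follow that plan. We bypass Ciardo's $d$-to-1 conjecture and do not prove it. Besides removing the assumption, we obtain small independent sets, arbitrary odd cycles as targets, and a quantum isomorphism.

**Quantum Isomorphism.** Atserias et al. [AMR+19] constructed non-isomorphic but quantum isomorphic graphs from a linear system and its homogenization. Our starting pair is theirs, written as a pair of Label Cover instances. It is known that quantum isomorphisms of graphs respect walks, and more generally the 2-dimensional Weisfeiler–Leman coloring [LMR20]. Lemma 6.3 is a form of this fact, and plays the role of the Walk Lifting lemma of [DDH+26].

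**Gaps between Equivalent Instances.** Atserias and Dawar [AD19] and Tucker-Foltz [TF24] constructed instances that are equivalent in counting logic but have very different optima. Dorfman et al. [DDH+26] ask for an isomorphism-preserving PCP theorem. They do not consider quantum strategies, and we do not resolve their question.

**Classical Hardness Reductions.** OpenAI recently proved the factor-two hardness of Vertex Cover [OAI26a] and the hardness of finding large independent sets in 3-colorable graphs [OAI26b]. The design of our reduction is taken from our recollection of [OAI26b]. This includes the circle-valued tables, the glued distance, the nearly antipodal edges, the use of Austin's junta theorem [Aus16], and mixtures with geometrically distributed coefficients. We have not checked this attribution against the manuscript.

We claim no novelty for the classical soundness statement, Theorem 7.1. We prove it in full and rely on nothing from [OAI26b]. Our contribution is that a reduction of this form yields quantum isomorphisms, together with Theorems 1.1–1.3.

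## 5 Our Setting

### 5.1 Preliminary: Quantum Homomorphisms and Isomorphisms

All Hilbert spaces are nonzero and finite-dimensional. A *measurement* is a finite family of orthogonal projections with sum $\mathbf 1$. Distinct members of a measurement have product zero. We use the standard algebraic forms of the games from Section 1 [CMN+07, MR16, AMR+19].

**Definition 5.1.** A *quantum homomorphism* from $H$ to $K$ consists of measurements $(E^x_c)_{c\in V(K)}$ on a common space, one for each $x\in V(H)$. We require $E^x_cE^{x'}_{c'}=0$ whenever $xx'$ is an edge and $cc'$ is not. The least $t$ for which $H$ has a quantum homomorphism to $K_t$ is $\chi_q(H)$.

**Definition 5.2.** A *quantum isomorphism* from $H$ to $G$ is a matrix $(p_{xy})_{x\in V(H),\,y\in V(G)}$ whose rows and columns are measurements on a common space. We require $p_{xy}p_{x'y'}=0$ whenever exactly one of $xx'$ and $yy'$ is an edge.

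Definition 5.2 also applies to graphs with loops. An independent set contains no vertex with a loop.

**Lemma 5.3 (Transfer).** *If there is a quantum isomorphism from $H$ to $G$, and $G\to K$, then $H$ has a quantum homomorphism to $K$.*

*Proof.* Let $h\colon G\to K$ be a homomorphism, and put $E^x_c=\sum_{y\in h^{-1}(c)}p_{xy}$. Suppose that $xx'$ is an edge and $cc'$ is not. Then no $y\in h^{-1}(c)$ is adjacent to any $y'\in h^{-1}(c')$, so every term of $E^x_cE^{x'}_{c'}$ vanishes. ∎

### 5.2 Label Cover Instances and Quantum Relabelings

An *instance* $\Gamma$ consists of:

- a finite bipartite graph with at least one edge, whose vertices are called left and right *questions*;
- a finite nonempty label set $A_u$ for each question $u$;
- a map $\pi_{ev}\colon A_e\to A_v$ for each edge $(e,v)$, where $e$ is on the left.

A labeling $(a_u)$ satisfies $(e,v)$ if $\pi_{ev}(a_e)=a_v$. The largest fraction of edges satisfied by a labeling is $\operatorname{val}(\Gamma)$.

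In the power $\Gamma^{\otimes N}$, the questions, edges and labels are $N$-tuples of those of $\Gamma$, and the maps act coordinatewise.

**Theorem 5.4 (Parallel Repetition [Raz98]).** *If $\operatorname{val}(\Gamma)<1$, then $\operatorname{val}(\Gamma^{\otimes N})\to0$ as $N\to\infty$.*

**Definition 5.5.** Let $\Gamma$ and $\Gamma'$ be instances on the same bipartite graph. A *quantum relabeling* from $\Gamma$ to $\Gamma'$ assigns to each question $u$ a measurement $(Q^u_\sigma)$, indexed by the bijections $\sigma\colon A_u\to A'_u$. All measurements act on a common space, and for every edge $(e,v)$,
$$Q^e_\sigma Q^v_{\sigma'}\ne0\quad\Longrightarrow\quad \sigma'\circ\pi_{ev}=\pi'_{ev}\circ\sigma .$$

In dimension one, this is an ordinary isomorphism of instances that fixes the questions.

### 5.3 The Prior and the Query

**Lemma 5.6.** *For every $\beta>0$, there are instances $\Gamma$ and $\Gamma'$ with $\operatorname{val}(\Gamma)<\beta$ and $\operatorname{val}(\Gamma')=1$, and a quantum relabeling from $\Gamma$ to $\Gamma'$.*

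*Proof.* The right questions are the cells of a $3\times3$ array, with labels in $\mathbb F_2$. The left questions are its three rows and three columns, which we call lines. The labels of a line are the assignments to its cells that have a prescribed parity. The map $\pi_{ev}$ reads the bit in cell $v$.

In $\Gamma_0$, all six parities are even, so the zero labeling has value 1. In $\Gamma_1$, the last column is odd and the other lines are even. Every cell lies on two lines, so adding the six equations shows that $\operatorname{val}(\Gamma_1)<1$.

Place the following products of Pauli matrices in the cells [Mer90, Per90]:
$$\begin{matrix} \mathbf 1\otimes Z& Z\otimes \mathbf 1& Z\otimes Z\\ X\otimes \mathbf 1& \mathbf 1\otimes X& X\otimes X\\ X\otimes Z& Z\otimes X& Y\otimes Y\end{matrix}$$
The operators on each line commute. Their product is $-\mathbf 1$ on the last column and $\mathbf 1$ on every other line. Read an eigenvalue $(-1)^b$ as the bit $b$. The joint eigenspaces of the operators of a question $u$ then form a measurement whose outcomes are labels $a$ of $u$ in $\Gamma_1$.

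Associate with the outcome $a$ the translation $b\mapsto b+a$. It is a bijection from the labels of $u$ in $\Gamma_1$ to its labels in $\Gamma_0$. All other bijections get the zero projection. If the projections for a line and one of its cells have nonzero product, then the two outcomes agree on that cell. So we have a quantum relabeling from $\Gamma_1$ to $\Gamma_0$.

Tensor products of these measurements, with coordinatewise bijections, give a quantum relabeling from $\Gamma_1^{\otimes N}$ to $\Gamma_0^{\otimes N}$. By Theorem 5.4, a large $N$ proves the lemma. ∎

## 6 Quantum Isomorphisms via an Isomorphism-Preserving Reduction

The reduction has four parameters: an odd integer $g\ge3$, integers $r,k\ge1$, and a probability distribution $\mu$ on $\{0,\dots,k\}^r$. It maps an instance $\Gamma$ to a finite graph $R(\Gamma)$, possibly with loops, whose vertices carry weights of sum one. This section proves the following for every choice of parameters.

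**Theorem 6.1.**

1. *If $\operatorname{val}(\Gamma)=1$, then $R(\Gamma)\to C_g$.*
2. *If there is a quantum relabeling from $\Gamma$ to $\Gamma'$, then there is a quantum isomorphism $(p_{xy})$ from $R(\Gamma)$ to $R(\Gamma')$ such that $x$ and $y$ have the same weight whenever $p_{xy}\ne0$.*

### 6.1 The Reduction

Let $\mathbb T=\mathbb R/\mathbb Z$, and let $|\cdot|$ denote distance to zero in $\mathbb T$. Put $\varepsilon=1/(2g)$.

**Views.** A *view* is a tuple $q=(q_S)_{S\subseteq[r]}$ of questions, with one entry for each subset of $[r]=\{1,\dots,r\}$. Its label set is $A_q=\prod_SA_{q_S}$.

Write $q\succeq q'$ if, for every $S$, either $q_S=q'_S$ or $(q_S,q'_S)$ is an edge with $q_S$ on the left. In this case, identities and edge maps combine to a map $\pi_{qq'}\colon A_q\to A_{q'}$.

**Points and distance.** A *point* is a pair $x=(q,\varphi)$ of a view and a table $\varphi\colon A_q\to\mathbb T$. Its *antipode* is $\bar x=(q,\varphi+\frac12)$. There are two kinds of *steps*, each of which may be taken in either direction:

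- from $(q,\varphi)$ to $(q,\psi)$, with length $\max_a|\varphi(a)-\psi(a)|$;
- from $(q,\varphi\circ\pi_{qq'})$ to $(q',\varphi)$, where $q\succeq q'$, with length zero.

Let $\operatorname{dist}(x,y)\in[0,\infty]$ be the infimum of the lengths of finite walks from $x$ to $y$. It is symmetric and satisfies the triangle inequality. Moreover, $\operatorname{dist}(\bar x,\bar y)=\operatorname{dist}(x,y)$.

**The graph.** The vertices of $R(\Gamma)$ are the points whose table entries are multiples of $1/(4g)$. Vertices $x$ and $y$ are adjacent if $\operatorname{dist}(\bar x,y)\le\varepsilon$. This relation is symmetric.

To *round* a point, replace each entry by the nearest multiple of $1/(4g)$, breaking ties upwards. Rounding moves a point by at most $\varepsilon/4$.

**The weights.** Let $\omega=(e_S,v_S)_{S\subseteq[r]}$ be a tuple of edges. It determines the view $q^*=(e_S)_S$ and, for $0\le i\le r$, the view $q^i$ given by
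$$q^i_S=\begin{cases}e_S&\text{if } i\in S,\\ v_S&\text{otherwise.}\end{cases}$$
Thus $q^0=(v_S)_S$ and $q^*\succeq q^i\succeq q^0$. Abbreviate
$$A_i=A_{q^i},\qquad \pi_i=\pi_{q^*q^i},\qquad \rho_i=\pi_{q^iq^0},$$
and note that $\rho_i\circ\pi_i=\pi_0$.

Given $s\in\{0,\dots,k\}^r$, real tables $\theta_i\in[0,1]^{A_i}$ for $i\in[r]$, and $z\in[0,1]^{A_0}$, define the point
$$x(\omega,s,\theta,z)=\Big(q^*,\ z\circ\pi_0+\sum_{i=1}^r\frac{s_i}{k}\,\theta_i\circ\pi_i \bmod 1\Big).\tag{1}$$
Choose $s\sim\mu$, and choose $\omega$, $\theta$ and $z$ uniformly, all independently. The weight of a vertex is the probability that the point (1) rounds to it.

### 6.2 Coloring the Prior

*Proof of Theorem 6.1(1).* A labeling of value 1 gives a label $a_q\in A_q$ for every view, with $\pi_{qq'}(a_q)=a_{q'}$ whenever $q\succeq q'$. Put $\operatorname{ev}(q,\varphi)=\varphi(a_q)$. A step changes $\operatorname{ev}$ by at most its length. So for adjacent vertices $x$ and $y$,
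$$\operatorname{ev}(y)-\operatorname{ev}(x)\in\Big[\frac{g-1}{2g},\frac{g+1}{2g}\Big]\pmod 1.$$
The numbers $(g\pm1)/2$ are consecutive integers. Hence $\lfloor g\operatorname{ev}(y)\rfloor-\lfloor g\operatorname{ev}(x)\rfloor$ equals one of them modulo $g$. The map $x\mapsto2\lfloor g\operatorname{ev}(x)\rfloor\bmod g$ therefore sends adjacent vertices to residues that differ by $\pm1$. ∎

### 6.3 Lifting Walks

Fix a quantum relabeling from $\Gamma$ to $\Gamma'$. Take one copy of its Hilbert space for each $S\subseteq[r]$. For a view $q$ and a coordinatewise bijection $\sigma=(\sigma_S)_S\colon A_q\to A'_q$, put
$$Q^q_\sigma=\bigotimes_SQ^{q_S}_{\sigma_S}.$$
For each $q$, these projections form a measurement. Checking each tensor factor shows that, for $q\succeq q'$,
$$Q^q_\sigma Q^{q'}_{\sigma'}\ne0\quad\Longrightarrow\quad\sigma'\circ\pi_{qq'}=\pi'_{qq'}\circ\sigma.\tag{2}$$

For a point $x=(q,\varphi)$ of $\Gamma$ and a point $y=(q,\psi)$ of $\Gamma'$, define
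$$p_{xy}=\sum_{\sigma:\ \varphi=\psi\circ\sigma}Q^q_\sigma .$$
Put $p_{xy}=0$ if the views differ.

Given $\sigma$, each of $\varphi$ and $\psi$ determines the other. So every row and every column of $p$ has finitely many nonzero entries, and these form a measurement. We also have $p_{\bar x\bar y}=p_{xy}$. If $p_{xy}\neq0$, then $x$ is a vertex exactly when $y$ is.

**Lemma 6.2 (Lifting a Step).** *Suppose that $p_{xy}p_{x'y'}\ne0$ and that a step joins $x$ to $x'$. Then a step of the same length joins $y$ to $y'$.*

*Proof.* Write $x=(q,\varphi)$, $x'=(q',\varphi')$, $y=(q,\psi)$ and $y'=(q',\psi')$. There are bijections $\sigma,\sigma'$ with
$$\varphi=\psi\circ\sigma,\qquad\varphi'=\psi'\circ\sigma',\qquad Q^q_\sigma Q^{q'}_{\sigma'}\ne0.$$

For a step of the first kind, $q=q'$, and hence $\sigma=\sigma'$. The maximum distance between $\psi$ and $\psi'$ then equals that between $\varphi$ and $\varphi'$.

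For a step of the second kind, suppose that $q\succeq q'$ and $\varphi=\varphi'\circ\pi_{qq'}$. By (2),
$$\psi\circ\sigma=\psi'\circ\sigma'\circ\pi_{qq'}=\psi'\circ\pi'_{qq'}\circ\sigma .$$
So $\psi=\psi'\circ\pi'_{qq'}$, as required. The opposite direction follows by taking adjoints. ∎

**Lemma 6.3 (Lifting a Walk).** *If $p_{xy}p_{x'y'}\ne0$, then $\operatorname{dist}(x,x')=\operatorname{dist}(y,y')$.*

*Proof.* Let $x=x_0,\dots,x_\ell=x'$ be a walk with $\ell\ge1$. Every row of $p$ sums to $\mathbf 1$, so
$$0\ne p_{xy}p_{x'y'}=\sum_{y_1,\dots,y_{\ell-1}}p_{x_0y}\,p_{x_1y_1}\cdots p_{x_{\ell-1}y_{\ell-1}}\,p_{x_\ell y'} .$$
Some term is nonzero. In that term, any two consecutive factors have nonzero product. By Lemma 6.2, the sequence $y,y_1,\dots,y_{\ell-1},y'$ is a walk of the same length. Hence $\operatorname{dist}(y,y')\le\operatorname{dist}(x,x')$.

Inverting the bijections gives a quantum relabeling from $\Gamma'$ to $\Gamma$, with the rows and columns of $p$ exchanged. This gives the reverse inequality. ∎

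*Proof of Theorem 6.1(2).* Restrict $p$ to vertices. Its rows and columns are still measurements. If $p_{xy}p_{x'y'}\ne0$, then $p_{\bar x\bar y}p_{x'y'}\ne0$. By Lemma 6.3, $\operatorname{dist}(\bar x,x')=\operatorname{dist}(\bar y,y')$. Thus $xx'$ is an edge exactly when $yy'$ is, and $p$ is a quantum isomorphism.

It remains to compare weights. Let $p_{xy}\ne0$, and write $x=(q,\psi\circ\sigma)$ and $y=(q,\psi)$ with $Q^q_\sigma\ne0$. Only tuples $\omega$ with $q^*=q$ contribute to the two weights. Condition on such an $\omega$ and on $s$.

For each $S$, choose $\sigma'_S$ with $Q^{e_S}_{\sigma_S}Q^{v_S}_{\sigma'_S}\ne0$. This is possible because the projections for $v_S$ sum to $\mathbf 1$. The maps $\sigma_S$ and $\sigma'_S$ combine to bijections $\sigma^i\colon A_i\to A'_i$ with
$$\sigma^i\circ\pi_i=\pi'_i\circ\sigma\qquad(0\le i\le r).$$
Couple the random tables of the two instances by $\theta_i=\theta'_i\circ\sigma^i$ and $z=z'\circ\sigma^0$. Then the table in (1) for $\Gamma$ is the table for $\Gamma'$ composed with $\sigma$. Rounding acts on each entry separately, so the first point rounds to $x$ exactly when the second rounds to $y$. ∎

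## 7 Small Independent Sets via Juntas

This section is entirely classical. Its goal is the following statement.

**Theorem 7.1.** *For every odd $g\ge3$ and every $\delta\in(0,1)$, there are parameters $r,k,\mu$ and a number $\beta>0$ with the following property. If $R(\Gamma)$ has an independent set of weight at least $\delta$, then $\operatorname{val}(\Gamma)\ge\beta$.*

The constants do not depend on $\Gamma$ or on the sizes of its label sets. We first prove an analytic lemma and a counting lemma.

### 7.1 Lipschitz Functions Are Close to Juntas

Let $A$ be a finite set, and give $[0,1]^A$ the uniform measure. The *influence* of $b\in A$ on a function $h$ is
$$\operatorname{Inf}_b(h)=\|h-\mathbb E_bh\|_2^2,$$
where $\mathbb E_b$ averages over coordinate $b$. Since $h\mapsto h-\mathbb E_bh$ is an orthogonal projection,
$$\big|\operatorname{Inf}_b(h)^{1/2}-\operatorname{Inf}_b(h')^{1/2}\big|\le\|h-h'\|_2.\tag{3}$$

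Part 2 of the next lemma is a case of Austin's theorem [Aus16]. We prove it by Friedgut's argument [Fri98]. We use Gaussian hypercontractivity [Nel73] in the following form: the part of a function $u$ of Hermite degree at most $\ell$ has squared $L^2$ norm at most $2^\ell\|u\|_{3/2}^2$.

**Lemma 7.2.** *For all $L,\eta>0$ there is a number $D(L,\eta)\ge1$ such that the following holds for every finite set $A$ and every $h\colon[0,1]^A\to\mathbb R$ that is $L$-Lipschitz in the maximum norm.*

1. *$\sum_b\operatorname{Inf}_b(h)\le L^2$.*
2. *There is a set $J\subseteq A$ with $|J|\le D(L,\eta)$ and $\|h-h^J\|_2^2\le\eta$. Here $h^J$ is the conditional expectation of $h$ given the coordinates in $J$.*
3. *If $\mathbb Eh=0$ and $\|h\|_2^2\ge2\eta$, then $\operatorname{Inf}_b(h)\ge\eta/D(L,\eta)$ for some $b$.*

*Proof.* Compose each coordinate with the standard Gaussian distribution function, which is 1-Lipschitz. This turns $h$ into an $L$-Lipschitz function $u$ on Gaussian space, and it respects norms, influences and conditional expectations. Almost everywhere, $\sum_b|\partial_bu|\le L$. In the orthonormal Hermite basis, indexed by $\nu\in\mathbb N^A$, we therefore have
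$$\sum_\nu|\nu|\,\hat u(\nu)^2=\sum_b\|\partial_bu\|_2^2\le L^2.\tag{4}$$
Part 1 follows, because $\operatorname{Inf}_b(h)=\sum_{\nu_b\ge1}\hat u(\nu)^2$.

For part 2, put $\ell=\lceil2L^2/\eta\rceil$, and choose $\kappa>0$ with $2^\ell L^{5/3}\kappa^{1/3}\le\eta/2$. Let $a_b=\|\partial_bu\|_1$, so that $\sum_ba_b\le L$. The set $J=\{b:a_b\ge\kappa\}$ has size at most $D(L,\eta):=\max(1,L/\kappa)$.

For $b\notin J$, hypercontractivity and the bound $|\partial_bu|\le L$ give
$$\sum_{\nu_b\ge1,\ |\nu|\le\ell}\hat u(\nu)^2\le2^\ell\|\partial_bu\|_{3/2}^2\le2^\ell(L^{1/2}a_b)^{4/3}\le2^\ell L^{2/3}\kappa^{1/3}a_b .$$
These bounds sum to at most $\eta/2$. By (4), the terms with $|\nu|>\ell$ contribute at most $\eta/2$ as well. Together they cover every $\nu$ whose support is not contained in $J$. This proves part 2.

For part 3, the function $h^J$ has mean zero and $\|h^J\|_2^2\ge\eta$. Each of its Hermite terms involves a coordinate of $J$. So $\sum_{b\in J}\operatorname{Inf}_b(h)\ge\eta$. ∎

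### 7.2 Intersecting Families Have Large Shadows

The *support* of $s\in\{0,\dots,k\}^r$ is $\operatorname{supp}(s)=\{i:s_i\ne0\}$. A family $\mathcal A$ of such vectors is *intersecting* if no two of its members have disjoint supports. Its *shadow* $\partial\mathcal A$ consists of the vectors obtained from a member by decreasing one nonzero coordinate by 1.

**Lemma 7.3.** *For all integers $k,M\ge1$ and every $\zeta\in(0,1)$, there are an integer $r$, a distribution $\mu$ on $\{0,\dots,k\}^r$, and a set $\mathcal T$ with $\mu(\mathcal T)\ge1-\zeta$ such that:*

1. *every $s\in\mathcal T$ has a coordinate equal to $k$;*
2. *every intersecting family $\mathcal A\subseteq\mathcal T$ satisfies $\mu(\mathcal A)\le\frac2M\,\mu(\partial\mathcal A)$.*

*Proof.* Put
$$\lambda=\lceil\ln(2/\zeta)\rceil,\qquad\Lambda=\lambda\sum_{j=1}^kM^{k-j},\qquad m=\lceil2\Lambda/\zeta\rceil,\qquad r=2mM\Lambda .$$
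Under $\mu$, the coordinates are independent. Each takes the value $j\in[k]$ with probability $\mu_j=\lambda M^{k-j}/r$, and the value 0 with probability $\mu_0=1-\Lambda/r\ge\frac12$. Thus
$$\mu_{j-1}=M\mu_j\quad(2\le j\le k),\qquad\mu_0\ge mM\mu_1 .$$

Let $\mathcal T$ consist of the vectors that have a coordinate equal to $k$ and a support of size at most $m$. The first condition fails with probability $(1-\lambda/r)^r\le\zeta/2$. By Markov's inequality, the second fails with probability at most $\Lambda/m\le\zeta/2$.

Let $\mathcal A\subseteq\mathcal T$ be nonempty and intersecting, and let $B$ be the support of one of its members. Then $|B|\le m$, and the support of every member meets $B$. For $s\in\mathcal A$, let $i(s)=\min(B\cap\operatorname{supp}(s))$. Obtain $s^-\in\partial\mathcal A$ by decreasing coordinate $i(s)$. We distinguish two kinds of members.

- If $s_{i(s)}\ge2$, then $\mu(s^-)=M\mu(s)$. The support is unchanged, so $s\mapsto s^-$ is injective on these members.
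- If $s_{i(s)}=1$, then $\mu(s^-)\ge mM\mu(s)$. Since $i(s)\in B$, at most $m$ of these members have the same image.

Each kind therefore has total measure at most $\mu(\partial\mathcal A)/M$. ∎

### 7.3 Proof of Theorem 7.1

**Parameters.** Put
$$L=16g,\qquad\tau=\frac{\delta}{4D(L,\delta/4)},\qquad k=\Big\lceil\frac{2L}{\sqrt\tau}\Big\rceil,\qquad d=\frac{4L^2}{\tau},\qquad M=\Big\lceil\frac{32d}{\delta}\Big\rceil .$$
Apply Lemma 7.3 with $\zeta=\delta/8$ to obtain $r$, $\mu$ and $\mathcal T$. Then put
$$\eta=\frac{\tau\delta}{8},\qquad D=D(rL,\eta),\qquad\beta=\frac{\delta}{8(k+1)^{2r}D^2}.$$
Let $I$ be an independent set of $R(\Gamma)$ of weight at least $\delta$.

**Step 1: An odd Lipschitz function.** Let $\xi\colon[0,\infty]\to[0,1]$ equal 1 on $[0,\varepsilon/4]$, equal 0 on $[\varepsilon/2,\infty]$, and be linear in between. For every point $x$, put
$$f(x)=\xi(\operatorname{dist}(x,I))-\xi(\operatorname{dist}(\bar x,I)).$$
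Then $|f|\le1$ and $f(\bar x)=-f(x)$. The function $f$ is Lipschitz with respect to $\operatorname{dist}$, with constant $8/\varepsilon=L$. In particular,
$$f(q,\varphi\circ\pi_{qq'})=f(q',\varphi)\qquad\text{whenever }q\succeq q'.\tag{5}$$

Suppose that $x$ rounds to a vertex $y\in I$. If some $y'\in I$ had $\operatorname{dist}(\bar x,y')<\varepsilon/2$, then $\operatorname{dist}(\bar y,y')<\varepsilon$, and $I$ would contain an edge or a loop. Hence $f(x)=1$.

Define a function on $[0,1]^{A_0}$ by
$$h_{\omega,s,\theta}(z)=f(x(\omega,s,\theta,z)).$$
It is $L$-Lipschitz in the maximum norm. Adding $\frac12$ modulo 1 to all entries of $z$ reverses its sign, so its mean is zero. The weight of $I$ gives $\mathbb E\|h_{\omega,s,\theta}\|_2^2\ge\delta$. Since these squared norms are at most 1,
$$\Pr_{\omega,s,\theta}\big[\|h_{\omega,s,\theta}\|_2^2\ge\delta/2\big]\ge\delta/2.\tag{6}$$

**Step 2: Lists that the provers can compute.** Put $F_{\omega,s}(\theta)=f(x(\omega,s,\theta,0))$. We regard it as a function of the tables $\theta_i$ with $i\in\operatorname{supp}(s)$ only. Its coordinate set is thus the disjoint union of the corresponding sets $A_i$.

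This function is $rL$-Lipschitz. By Lemma 7.2, there is a set $J=J(\omega,s)$ of at most $D$ coordinates with $\|F_{\omega,s}-F_{\omega,s}^J\|_2^2\le\eta$. Choose $J$ by a fixed rule that depends only on the function and its coordinate set.

**Claim 7.4.** *Fix $S\subseteq[r]$ and all edges of $\omega$ other than $(e_S,v_S)$. If $\operatorname{supp}(s)\subseteq S$, then $J(\omega,s)$ depends only on $e_S$. If $\operatorname{supp}(s)\cap S=\emptyset$, then it depends only on $v_S$.*

*Proof.* In the first case, $q^*$ and all views $q^i$ with $i\in\operatorname{supp}(s)$ have the entry $e_S$ at position $S$. So $v_S$ does not occur in the definition of $F_{\omega,s}$.

In the second case, obtain $q'$ from $q^*$ by replacing the entry at position $S$ with $v_S$. Then $q^*\succeq q'\succeq q^i$ for all $i\in\operatorname{supp}(s)$. By (5),
$$F_{\omega,s}(\theta)=f\Big(q',\sum_{i\in\operatorname{supp}(s)}\frac{s_i}k\,\theta_i\circ\pi_{q'q^i}\bmod1\Big).$$
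Neither this expression nor its coordinate set involves $e_S$. ∎

Let $J_0(\omega,s)\subseteq A_0$ be the image of $J(\omega,s)$, where a coordinate $a\in A_i$ is mapped to $\rho_i(a)$.

**Step 3: Influential labels lie in the lists.** Let $s\in\mathcal T$, and let $j$ be the first index with $s_j=k$. Obtain $\theta^z$ from $\theta$ by replacing $\theta_j$ with the fractional part of $\theta_j+z\circ\rho_j$. The coefficient of $\theta_j$ in (1) is 1, so
$$h_{\omega,s,\theta}(z)=F_{\omega,s}(\theta^z).$$
Define $\tilde h_{\omega,s,\theta}(z)=F^J_{\omega,s}(\theta^z)$. This function depends only on the coordinates of $z$ in $J_0(\omega,s)$. For every fixed $z$, the tuple $\theta^z$ is uniform when $\theta$ is. Hence
$$\mathbb E_\theta\|h_{\omega,s,\theta}-\tilde h_{\omega,s,\theta}\|_2^2\le\eta.\tag{7}$$

Call a triple $(\omega,s,\theta)$ *good* if
$$s\in\mathcal T,\qquad\|h_{\omega,s,\theta}\|_2^2\ge\delta/2,\qquad\|h_{\omega,s,\theta}-\tilde h_{\omega,s,\theta}\|_2^2<\tau .$$
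By (6), (7) and Markov's inequality, a triple is good with probability at least $\delta/2-\delta/8-\delta/8=\delta/4$.

For a good triple, Lemma 7.2(3) gives a label $b\in A_0$ with $\operatorname{Inf}_b(h_{\omega,s,\theta})\ge\tau$. Every such label lies in $J_0(\omega,s)$. Otherwise its influence on $\tilde h_{\omega,s,\theta}$ would be zero, contradicting (3).

**Step 4: Two disjoint mixtures share a label.** With probability at least $\delta/8$ over $(\omega,\theta)$, the vectors $s$ that make the triple good have measure at least $\delta/8$. Fix such a pair, and write $h_s=h_{\omega,s,\theta}$. For $b\in A_0$, let
$$\mathcal A_b=\{s:(\omega,s,\theta)\text{ is good and }\operatorname{Inf}_b(h_s)\ge\tau\}.$$
By Step 3, $\sum_b\mu(\mathcal A_b)\ge\delta/8$.

Decreasing one coordinate of $s$ by 1 moves the point (1) by at most $1/k$. It therefore changes $h_s$ by at most $L/k\le\sqrt\tau/2$ everywhere. By (3), every $s\in\partial\mathcal A_b$ has $\operatorname{Inf}_b(h_s)\ge\tau/4$. By Lemma 7.2(1), each vector lies in at most $d$ of the shadows $\partial\mathcal A_b$.

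If all the families $\mathcal A_b$ were intersecting, Lemma 7.3 would give
$$\frac\delta8\le\sum_b\mu(\mathcal A_b)\le\frac2M\sum_b\mu(\partial\mathcal A_b)\le\frac{2d}M\le\frac\delta{16},$$
which is false. So some $\mathcal A_b$ contains vectors $s,s'$ with disjoint supports. By Step 3,
$$J_0(\omega,s)\cap J_0(\omega,s')\ne\emptyset.\tag{8}$$

**Step 5: Decoding.** Condition (8) does not involve $\theta$. There are at most $(k+1)^{2r}$ pairs of vectors. So one fixed pair $s,s'$ with disjoint supports satisfies (8) with probability at least $\delta/(8(k+1)^{2r})$ over $\omega$.

Put $S=\operatorname{supp}(s)$. Fix all edges of $\omega$ other than $(e_S,v_S)$ so that this lower bound still holds for a uniform edge $(e_S,v_S)$. By Claim 7.4, $J(\omega,s)$ is now a function of $e_S$, and $J(\omega,s')$ is a function of $v_S$.

Label each left question by the $S$-component of a uniformly random element of its list $J(\omega,s)$. Independently, label each right question by the $S$-component of a uniformly random element of its list $J(\omega,s')$. Use an arbitrary label when a question is isolated or its list is empty. These are valid labels, because $q^i_S=e_S$ for $i\in S$ and $q^i_S=v_S$ for $i\in\operatorname{supp}(s')$.

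When (8) holds, the two chosen elements have the same image in $A_0$ with probability at least $D^{-2}$. Comparing the $S$-components of these images shows that the edge $(e_S,v_S)$ is then satisfied. The expected value of the labeling is therefore at least $\beta$. ∎

## 8 Conclusion

It remains to apply the reduction to the prior and the query, and to remove the weights.

### 8.1 Proof of the Main Theorems

*Proof of Theorem 1.1.* We may assume $\delta<1$. Take $r,k,\mu,\beta$ from Theorem 7.1, applied to $g$ and $\delta/2$. Take the query $\Gamma$ and the prior $\Gamma'$ from Lemma 5.6, applied to $\beta$. Every independent set of $R(\Gamma)$ then has weight less than $\delta/2$.

By Theorem 6.1, $R(\Gamma')\to C_g$, and there is a weight-preserving quantum isomorphism $p$ from $R(\Gamma)$ to $R(\Gamma')$. The homomorphism shows that $R(\Gamma')$ has no loops. For each vertex $x$ of $R(\Gamma)$, some $p_{xy}p_{xy}$ is nonzero, so $R(\Gamma)$ has no loops either.

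Let $n_0$ be the number of vertices of $R(\Gamma)$, and let $B\ge2n_0/\delta$. In both graphs, replace each vertex of weight $w$ by $\lceil Bw\rceil$ numbered copies. Two copies are adjacent exactly when their originals are. Let $H$ be the graph obtained from $R(\Gamma)$, and $G$ the graph obtained from $R(\Gamma')$.

Since $p$ preserves weights, the matrix with entries
$$p_{(x,i),(y,j)}=\begin{cases}p_{xy}&\text{if }i=j,\\0&\text{otherwise}\end{cases}$$
is a quantum isomorphism from $H$ to $G$. Summing its entries by rows and by columns shows that the two graphs have the same order $n$. Clearly $n\ge B$ and $G\to C_g$.

An independent set of $H$ projects to an independent set of $R(\Gamma)$. Hence
$$\alpha(H)\le B\delta/2+n_0\le\delta B\le\delta n .$$
Finally, $\chi(G)\le\chi(C_g)=3$. Pulling back a random rotation of a maximum independent set of $C_g$ gives $\alpha(G)\ge\frac{g-1}{2g}n$. ∎

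*Proof of Theorem 1.2.* Suppose that $K$ is bipartite. Merging outcomes turns a quantum homomorphism to $K$ into one to $K_2$. Along every edge $xx'$ we then have $E^x_1=E^x_1E^{x'}_2=E^{x'}_2$. Going around an odd cycle would give $E^x_1=E^x_2$, which is impossible for two projections with product zero and sum $\mathbf 1$. So the source graph is bipartite.

Suppose instead that $K$ contains an odd cycle $C_g$. Take $G$ and $H$ from Theorem 1.1. Then $G\to K$, so $H$ has a quantum homomorphism to $K$ by Lemma 5.3. On the other hand,
$$\chi_f(H)\ge n/\alpha(H)\ge1/\delta .$$
For $K=K_3$ and $\delta<1/\max(t,2)$, this gives $\chi_q(H)\le3$ and $\chi_f(H)>t$. The graph $H$ is not bipartite, so $\chi_q(H)=3$. ∎

*Proof of Theorem 1.3.* By Theorem 1.2, choose $H$ with $\chi_q(H)=3$ and $\chi(H)>7^{4^c}$.

Let the players share a maximally entangled state. On inputs $x$ and $x'$, Alice measures with $(E^x_a)_a$ and Bob with the transposes of $(E^{x'}_b)_b$. The probability of the outcomes $(a,b)$ is proportional to $\operatorname{tr}(E^x_aE^{x'}_b)$. So the outcomes always agree if $x=x'$, and always differ if $xx'$ is an edge. Alice sends her outcome, which is one trit, and Bob compares it with his own.

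Now consider an exact protocol without prior entanglement that exchanges at most $c$ qubits. Let $T(x,x')$ be its probability of answering "equal" on an arbitrary pair of inputs. The acceptance matrix of any such protocol has rank at most $4^c$ [BdW01]. Thus the rows of $T$ lie in the unit ball, for the maximum norm, of a real space of dimension at most $4^c$. By the standard volume bound, this ball has a $\frac13$-net of size at most $7^{4^c}$.

Color each vertex by a net point closest to its row. If $xx'$ is an edge, then $T(x,x)=1$ and $T(x',x)=0$. The two rows are at distance 1, so they receive different colors. Hence $\chi(H)\le7^{4^c}$, a contradiction. ∎

## References

- **[AD19]** A. Atserias and A. Dawar. Definable inapproximability: new challenges for Duplicator. *J. Logic Comput.*, 2019. arXiv:1806.11307.
- **[AHKS06]** D. Avis, J. Hasegawa, Y. Kikuchi and Y. Sasaki. A quantum protocol to win the graph colouring game on all Hadamard graphs. *IEICE Trans. Fundamentals*, 2006.
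- **[AMR+19]** A. Atserias, L. Mančinska, D. Roberson, R. Šámal, S. Severini and A. Varvitsiotis. Quantum and non-signalling graph isomorphisms. *J. Combin. Theory Ser. B*, 2019.
- **[Aus16]** T. Austin. On the failure of concentration for the $\ell^\infty$-ball. *Israel J. Math.*, 2016.
- **[BCW98]** H. Buhrman, R. Cleve and A. Wigderson. Quantum vs. classical communication and computation. *STOC*, 1998.
- **[BdW01]** H. Buhrman and R. de Wolf. Communication complexity lower bounds by polynomials. *CCC*, 2001.
- **[Cia25]** L. Ciardo. On the quantum chromatic gap. arXiv preprint, 2025.
- **[CMN+07]** P. Cameron, A. Montanaro, M. Newman, S. Severini and A. Winter. On the quantum chromatic number of a graph. *Electron. J. Combin.*, 2007.
- **[DDH+26]** D. Dorfman, S. Döring, M. G. Herold, D. Neuen, J. Spoerhase, D. Nanongkai and Z. Wu. Can we break fine-grained and NP-hardness barriers if we've seen the graph before? The Isomorphic-Priors model. arXiv:2609.37979, 2026.
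- **[FR87]** P. Frankl and V. Rödl. Forbidden intersections. *Trans. Amer. Math. Soc.*, 1987.
- **[Fri98]** E. Friedgut. Boolean functions with low average sensitivity depend on few coordinates. *Combinatorica*, 1998.
- **[LMR20]** M. Lupini, L. Mančinska and D. Roberson. Nonlocal games and quantum permutation groups. *J. Funct. Anal.*, 2020.
- **[Mer90]** N. D. Mermin. Simple unified form for the major no-hidden-variables theorems. *Phys. Rev. Lett.*, 1990.
- **[MR16]** L. Mančinska and D. Roberson. Quantum homomorphisms. *J. Combin. Theory Ser. B*, 2016.
- **[MR20]** L. Mančinska and D. Roberson. Quantum isomorphism is equivalent to equality of homomorphism counts from planar graphs. *FOCS*, 2020.
- **[Nel73]** E. Nelson. The free Markoff field. *J. Funct. Anal.*, 1973.
- **[OAI26a]** OpenAI. The factor-two hardness threshold for Vertex Cover. Preprint, github.com/openai/math, 2026.
- **[OAI26b]** OpenAI. Hardness of finding large independent sets in three-colorable graphs. Preprint, 2026. Cited from memory.
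- **[Per90]** A. Peres. Incompatible results of quantum measurements. *Phys. Lett. A*, 1990.
- **[Raz98]** R. Raz. A parallel repetition theorem. *SIAM J. Comput.*, 1998.
- **[TF24]** J. Tucker-Foltz. Inapproximability of Unique Games in fixed-point logic with counting. *Log. Methods Comput. Sci.*, 2024. arXiv:2104.04566.
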